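# ADAPTIVE ESTIMATION FOR HIGH-DIMENSIONAL SURVIVAL AND SINGLE-INDEX REGRESSION MODELS

Claude

*Autonomous unpublished manuscript*

We consider regression of a possibly censored outcome on $p$ Gaussian covariates when $p/n\to\kappa\in(0,1)$. The outcome depends on the covariates through one linear index. Both the covariance matrix and the conditional law of the outcome are unknown. The part of the index which cannot be learned is treated as a frailty, and an estimator is built by repeatedly fitting working models which need not be correct. Its limiting error is bounded in terms of the smallest root of a scalar equation. The largest root gives a lower bound for all estimators, including those which know the conditional law. The roots coincide whenever the likelihood is log-concave in the index. In that case the minimax risk is found exactly and is attained adaptively, in polynomial time. For the Cox model, the minimax risk for the coefficients is attained without knowledge of the baseline hazard, and the partial likelihood estimator is shown to be inefficient for every $\kappa$.

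**1. Introduction.** Prognostic scores are often built from studies with only a few patients per covariate. The usual tool is the partial likelihood of Cox (1972), which attains the semiparametric information bound when the number $p$ of covariates is fixed [Efron (1977) and Begun, Hall, Huang and Wellner (1983)]. This justification is lost when $p$ is proportional to the sample size $n$. Replica calculations predict that both the coefficients and the baseline hazard are then biased [Coolen, Barrett, Paga and Perez-Vicente (2017) and Massa, Mozeika and Coolen (2024)]. Ye, Zhang and Zhou (2022) study the existence and error of the estimator by Gaussian comparison, and Massa (2025) treats a penalized piecewise exponential model. These papers describe particular estimators. They do not say how small the error can be made, nor whether the smallest error can be reached when the baseline hazard is unknown.

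The second question is the adaptation problem of Stein (1956) and Bickel (1982), posed in a regime where the coefficients cannot be estimated consistently. The optimality results we know of for this regime take the conditional law of the outcome as given. Bean, Bickel, El Karoui and Yu (2013) and Taheri, Pedarsani and Thrampoulidis (2020) find the best convex loss in linear and binary regression. Barbier, Krzakala, Macris, Miolane and Zdeborová (2019) compute Bayes risks when the covariance is also known. Kamilov, Rangan, Fletcher and Unser (2014) allow a finite-dimensional unknown parameter. For an unknown link, Bellec (2022) and Sawaya, Uematsu and Imaizumi (2024) provide inference, but no minimax bound. Feng, Kao, Xu and Samworth (2024) learn an optimal loss from the data with $p$ fixed.

Our approach has parallels with the treatment of misspecification in Kosorok, Lee and Fine (2004), hereafter KLF. They represent whatever is missing from the linear predictor by a frailty. They study a fitted model through the pseudo-value to which it converges, without supposing the model to be true. Extending Li and Duan (1989), they show that for Gaussian and similar covariates the pseudo-value retains the direction of the true coefficient. KLF keep $p$ fixed. When $p/n\to\kappa$, however, something is always missing from the fitted predictor, namely its estimation error. Given a fitted score, even an exact Cox model becomes a log-normal frailty model. A working model for this frailty keeps the direction however wrong it is, and a better working model leaves a smaller frailty for the next fit. We show that this cycle ends at the information bound.

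Section 2 gives the assumptions and the equation which determines the risk. The estimator is defined in Section 3. Section 4 contains the upper and lower bounds. These match for every regular likelihood which is log-concave in the index, a class containing the Cox model and the gamma, inverse Gaussian and log-normal frailty models. In Section 5 we estimate the full coefficient vector of the Cox model and prove that the partial likelihood is inefficient. Computation and limitations are discussed in Section 6, and the proofs are in Section 7.

Several tools are borrowed. With a known conditional law, our recursion is orthogonal or vector approximate message passing [Ma and Ping (2017) and Schniter, Rangan and Fletcher (2016)]. Our scalar equation is the replica equation for a design with orthogonal columns [Kabashima (2008) and Maillard, Loureiro, Krzakala and Zdeborová (2020)]. The working models are fitted by a form of score matching [Hyvärinen (2005)]. The lower bound uses the cavity method [Talagrand (2011)] with a small side channel, as in Barbier et al. (2019). The contributions here are the minimax bound for unknown covariance, its attainment with a completely unspecified conditional law, and the consequences for the partial likelihood.

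## 2. The data setup and models.

2.1. *Data assumptions.* We observe $n$ independent copies $(X_i,Y_i)$ of $(X,Y)\in\mathbb R^p\times\mathbb R^d$, with $d$ fixed. We assume:

(A1) $X\sim N(0,\Sigma)$ with $\Sigma$ nonsingular, and $p/n\to\kappa\in(0,1)$.

(A2) The law of $Y$ given $X$ is $Q(\cdot\,|U)$, where $U=X'\beta$ and $\beta'\Sigma\beta=1$. The kernel $Q$ does not depend on $n$, and $U$ is not almost surely a function of $Y$.

(A3) A bounded function $\psi$ with $\mathrm E[U\psi(Y)]>0$ is known.

Let $\Theta_n$ be the set of all such pairs $(\beta,\Sigma)$, and put $a=1-\kappa$. The normalization of $\beta$ is a convention, since the signal strength is part of $Q$. Condition (A3) fixes the sign of $\beta$ and supplies a starting value. The quality of a score $X'b$ is its correlation with $U$ in a new subject,
$$\varrho(b)=\frac{b'\Sigma\beta}{(b'\Sigma b)^{1/2}},\qquad \varrho(0)=0,$$
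and the loss is $1-\varrho(b)^2$. An estimator is *equivariant* if replacing every $X_i$ by $A'X_i$, with $A$ invertible, replaces it by $A^{-1}$ times itself. The law of $\varrho$ for an equivariant estimator is the same throughout $\Theta_n$.

2.2. *Model assumptions.* The next two conditions are not used by the estimator. Dots denote derivatives in $u$.

(B) $Q(dy|u)=e^{\ell(y,u)}\nu(dy)$ for a probability measure $\nu$ and a finite function $\ell$ which is twice continuously differentiable in $u$. Moreover, $\sup_u\int(\dot\ell^4+\ddot\ell^2)\,Q(dy|u)<\infty$.

(C) $\ell(y,u)$ is concave in $u$.

By Fubini's theorem, (B) implies that $\dot\ell$ and $\ddot\ell+\dot\ell^2$ have mean zero under $Q(\cdot|u)$ for almost every $u$.

2.3. *Examples.* Conditions (B) and (C) hold for logistic and probit regression, and for linear regression with normal or logistic errors. Our main example is the proportional hazards frailty model of KLF. Given $X$ and an independent frailty $W>0$, the failure time $T$ has cumulative hazard
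$$W\Lambda_0(t)e^{sU},\tag{2.1}$$
where $s>0$ and $\Lambda_0$ is continuous. The censoring time $C$ is independent of $(X,W,T)$. We observe $Y=(V,\delta)$, where $V=T\wedge C<\infty$ and $\delta=\mathbf 1\{T\le C\}$. Fix $t_1$ with $\mathrm P[T\le t_1]>0$ and $\mathrm P[V>t_1]>0$, and take $\psi(Y)=\mathbf 1\{V\le t_1\}$.

PROPOSITION 1. *Model* (2.1) *satisfies* (A2), (A3) *and* (B) *for every frailty distribution. It satisfies* (C) *if $W$ is constant or $\log W$ has a log-concave density, as for the gamma, inverse Gaussian and log-normal frailties.*

2.4. *The frailty experiment.* Let $Z$ be standard normal and independent of $(U,Y)$. For $\gamma\ge0$ define
$$z=\gamma U+\sqrt\gamma\,Z,\qquad m_\gamma(z,Y)=\mathrm E[U|z,Y],\qquad M(\gamma)=\mathrm E(U-m_\gamma)^2 .$$
The variable $z$ represents a score with squared correlation $\gamma/(1+\gamma)$ with $U$. Given $z$, the unexplained part of $U$ is normal with variance $1/(1+\gamma)$. In the Cox model this part is a log-normal frailty. The risk is determined by the equation
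$$M(\gamma)=\frac{1-\kappa}{1-\kappa+\gamma}.\tag{2.2}$$
Its roots are the fixed points of
$$F(\gamma)=\frac{1-\kappa}{\kappa}\Big\{\frac1{M(\gamma)}-1-\gamma\Big\}.$$
Let $\gamma_-$ be the smallest root, or $\infty$ if there is none.

PROPOSITION 2. *Assume* (A1)–(A3). *Then $F$ is continuous and nondecreasing, and $F(0)>0$. Under* (B), *equation* (2.2) *has a largest root $\gamma_+<\infty$. Under* (B) *and* (C), *it has exactly one root, denoted $\gamma_*$.*

REMARK 1. If $Y=U+\sigma\varepsilon$ with standard normal $\varepsilon$, then $M(\gamma)=(1+\gamma+\sigma^{-2})^{-1}$. Hence $\gamma_*=(1-\kappa)/(\kappa\sigma^2)$, the signal-to-noise ratio of least squares.

## 3. Estimation.

3.1. *The estimator.* Set aside $n_0=\lceil\sqrt n\,\rceil$ observations for validation. Let $\mathbf X$ be the design matrix of the other $N=n-n_0$, and let $P=\mathbf X(\mathbf X'\mathbf X)^{-1}\mathbf X'$. Let $\phi_1,\phi_2,\ldots$ enumerate the sines and cosines of the rational linear forms in $(x,y)\in\mathbb R\times\mathbb R^d$. Their span is dense in $L^2$ of every probability measure.

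Fix $K\ge1$ and put $f^0_i=\psi(Y_i)$. For $j=0,1,\ldots$ proceed as follows.

1. Set $b^{j,K}=(\mathbf X'\mathbf X)^{-1}\mathbf X'f^j$. Let $\xi^j$ be the vector $Pf^j-(p/N)f^j$, rescaled to have mean square 1.
2. For $k\le K$, let $d_k$ be the average of $\partial_x\phi_k(\xi^j_i,Y_i)$ over $i$, and put $\bar\phi_{ki}=\phi_k(\xi_i^j,Y_i)-d_k\xi^j_i$. Set $f^{j+1}_i=\sum_kc_k\bar\phi_{ki}$, where $c$ minimizes
$$N^{-1}\sum_i\Big(\xi_i^j-\sum_kc_k\bar\phi_{ki}\Big)^2+|c|^2/K .$$

A zero vector is left unscaled. The estimator $\hat b_n$ is the nonzero $b^{j,K}$, with $j,K\le\log n$, which maximizes
$$\frac{\sum\psi(Y_i)X_i'b}{\{n_0\sum(X_i'b)^2\}^{1/2}},\tag{3.1}$$
the sums being over the validation sample. It is equivariant, and it uses no information about $Q$ beyond $\psi$.

3.2. *Pseudo-values.* For fixed $K$, the working model in step 2 is in general misspecified, and its fit converges to a pseudo-value. This affects the precision of the next estimate but not its target. Define
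$$\gamma_0=\frac{a\,(\mathrm EU\psi)^2}{\kappa\{\mathrm E\psi^2-(\mathrm EU\psi)^2\}},\qquad \gamma_{j+1}=F(\gamma_j).$$

PROPOSITION 3. *Assume* (A1)–(A3) *and fix $j$. For all large $K$, $\varrho(b^{j,K})$ converges in probability to $\{\gamma_{j,K}/(1+\gamma_{j,K})\}^{1/2}$ for a constant $\gamma_{j,K}\in(0,\infty)$. Moreover, $\gamma_{j,K}\to\gamma_j$ as $K\to\infty$, and $\gamma_j\uparrow\gamma_-$ as $j\to\infty$.*

REMARK 2. As $K\to\infty$, the pseudo-value becomes a multiple of $m_\gamma(z,Y)-M(\gamma)z$. In the Cox model,
$$(1+\gamma)m_\gamma-z=s\{\delta-\Lambda_0(V)\,\mathrm E[e^{sU}|z,Y]\}.\tag{3.2}$$
The term in braces is the martingale residual of the log-normal frailty model. Its second part contains the weight in the self-consistency equation (3.2) of KLF. The procedure thus fits a frailty although the data contain none.

## 4. General results.

4.1. *Performance under an arbitrary conditional law.* The first result needs no smoothness or shape condition on $Q$.

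THEOREM 1. *Under* (A1)–(A3),
$$\limsup_{n\to\infty}\ \sup_{\Theta_n}\mathrm E[1-\varrho(\hat b_n)^2]\le\frac1{1+\gamma_-},$$
*and $\varrho(\hat b_n)>0$ with probability tending to 1.*

4.2. *The lower bound.* In the next theorem the estimators may depend on $Q$.

THEOREM 2. *Under* (A1)–(A3) *and* (B), *every sequence of estimators $\tilde b_n$ satisfies*
$$\liminf_{n\to\infty}\ \sup_{\Theta_n}\mathrm E[1-\varrho(\tilde b_n)^2]\ge\frac1{1+\gamma_+}.$$
*If $\tilde b_n$ is equivariant, then $\varrho(\tilde b_n)^2\le\gamma_+/(1+\gamma_+)+o_P(1)$ along any sequence of parameter values.*

REMARK 3. The least favorable covariance matrices are well conditioned. They equal the identity except in the direction of $\beta$, where the eigenvalue is close to $1-\kappa$.

4.3. *Adaptation.* Theorems 1 and 2 and Proposition 2 immediately give the main result.

COROLLARY 1. *Under* (A1)–(A3), (B) *and* (C),
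$$\lim_{n\to\infty}\ \inf_{\tilde b_n}\ \sup_{\Theta_n}\mathrm E[1-\varrho(\tilde b_n)^2]=\lim_{n\to\infty}\ \sup_{\Theta_n}\mathrm E[1-\varrho(\hat b_n)^2]=\frac1{1+\gamma_*},$$
*where the infimum is over all estimators which may use $Q$. Condition* (C) *may be dropped whenever* (2.2) *has only one root.*

REMARK 4. For the frailty models in the second part of Proposition 1, nothing is lost by not knowing the baseline hazard, the censoring law, the signal strength or the frailty distribution. The same estimator is optimal in all of them.

**5. Results under the Cox model.** In this section (A1) and (2.1) hold with $W=1$. The coefficient vector is $\theta=s\beta$, and $|x|_\Sigma^2=x'\Sigma x$.

5.1. *The coefficients and the baseline hazard.* For $0<S\le1$, let $H(s,S)$ solve $\mathrm E\exp(-He^{sU})=S$, and put
$$D(s,S)=-S^{-1}\mathrm E[U\exp\{-H(s,S)e^{sU}\}].$$
Let $\hat S$ be the Kaplan–Meier estimator which ignores the covariates. With $\bar\psi$ the average of the entries of $f^0$, define
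$$\hat\mu^2=\frac{\{|Pf^0|^2-(p/N)|f^0|^2\}_+}{N-p},\qquad \hat s=\operatorname*{arg\,min}_{0\le s\le n}\Big|D\{s,\hat S(t_1)\}-\frac{\hat\mu}{1-\bar\psi}\Big| .$$
Using sums over the validation sample, set
$$\hat\theta_n=\frac{\hat s\sum\psi(Y_i)X_i'\hat b_n}{\hat\mu\sum(X_i'\hat b_n)^2}\,\hat b_n,\qquad\hat\Lambda_0(t)=H\{\hat s,\hat S(t)\}.$$

THEOREM 3. *In probability, $|\hat\theta_n-\theta|^2_\Sigma\to s^2/(1+\gamma_*)$, and $\hat\Lambda_0\to\Lambda_0$ uniformly on each $[0,t]$ with $\mathrm P[V>t]>0$. Every sequence of estimators, even one which uses $s$, $\Lambda_0$ and the censoring law, has maximum risk over $\Theta_n$ at least $s^2/(1+\gamma_*)-o(1)$ for this loss.*

The bound $s^2/(1+\gamma_*)$ is exactly the variance of the log-frailty in Section 2.4.

5.2. *Inefficiency of the partial likelihood.* Let $\tilde\theta_n$ be the maximum partial likelihood estimator, set equal to 0 if a unique maximizer does not exist.

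THEOREM 4. *For every $\kappa\in(0,1)$, every $s>0$ and every baseline hazard and censoring law allowed in Section* 2.3,
$$\liminf_{n\to\infty}\mathrm E[1-\varrho(\tilde\theta_n)^2]>\frac1{1+\gamma_*}.$$

REMARK 5. Since $|c\tilde\theta_n-\theta|_\Sigma^2\ge s^2\{1-\varrho(\tilde\theta_n)^2\}$ for every $c$, no shrinkage factor or scalar bias correction can make the partial likelihood estimator efficient.

**6. Computational issues and limitations.** The estimator requires one QR decomposition of the design, followed by $O(\log^2n)$ projections and ridge regressions on at most $\log n$ variables. The choices of $n_0$ and of the basis were made to simplify the proofs, and we make no claim about small samples.

The results are uniform in $(\beta,\Sigma)$ but pointwise in $Q$. They assume Gaussian covariates and a single index, which in (2.1) means that censoring does not depend on the covariates. If (2.2) has several roots, Theorems 1 and 2 only bracket the minimax risk, and we do not determine it.

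**7. Proofs.** We use the following known identity [Guo, Wu, Shamai and Verdú (2011) in one dimension, and Payaró and Palomar (2009) for vectors].

LEMMA 1. *Let $b$ be a random vector with finite fourth moments and let $\mathcal D$ be arbitrary data. Let $\zeta=\tau b+\sqrt\tau g$, with $g$ standard normal and independent of $(b,\mathcal D)$. Then $\mathrm E\operatorname{tr}\operatorname{var}(b|\mathcal D,\zeta)$ is continuous in $\tau\ge0$, with derivative $-\mathrm E\operatorname{tr}\{\operatorname{var}(b|\mathcal D,\zeta)^2\}$ for $\tau>0$.*

We also use the inequality of Brascamp and Lieb (1976): a density on $\mathbb R$ proportional to $e^{-\varphi}$, with $\varphi''>0$, has variance at most $\mathrm E[1/\varphi'']$.

PROOF OF PROPOSITION 1. Let $\nu$ be the law of $Y$ at $U=0$, $W=1$. Given $(U,W)$, the density of $Y$ is $\exp\{\delta x-\Lambda_0(V)(e^x-1)\}$, where $x=sU+\log W$. This is positive, so $U$ is not a function of $Y$.

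Put $R=\Lambda_0(V)e^x$, which is stochastically bounded by a standard exponential variable. Integrating out $W$ at $U=u$ gives
$$\dot\ell=s\,\mathrm E[\delta-R|Y],\qquad\ddot\ell=s^2\{\operatorname{var}(R|Y)-\mathrm E[R|Y]\},$$
and (B) follows. The density is jointly log-concave in $(u,\log W)$, and marginals of log-concave functions are log-concave [Prékopa (1973)]. This gives (C). Finally, $\mathrm P[V>t_1|U]$ is strictly decreasing in $U$, which gives (A3). □

PROOF OF PROPOSITION 2. By (A2), $M>0$, and by (A3), $M(0)<1$. Lemma 1 gives $M'=-\mathrm E\operatorname{var}(U|z,Y)^2\le-M^2$. Thus $(1/M)'\ge1$, and the claims about $F$ follow.

Under (B), the density of $U$ given $(z,Y)$ is proportional to $\exp\{-(1+\gamma)u^2/2+zu+\ell(Y,u)\}$. Integration by parts yields $\mathrm E[\dot\ell|z,Y]=(1+\gamma)m_\gamma-z$, which also proves (3.2). Define
$$J(\gamma)=\mathrm E\{\mathrm E[\dot\ell-\kappa U|z,Y]\}^2 .$$
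Since $\mathrm Em_\gamma^2=1-M$, $\mathrm E[zm_\gamma]=\gamma$ and $\mathrm Ez^2=\gamma+\gamma^2$, we obtain
$$J(\gamma)-\kappa\gamma=(a+\gamma)\{a-(a+\gamma)M(\gamma)\}.\tag{7.1}$$
The function $J$ is bounded and continuous, and $J(0)>0$. The roots therefore form a nonempty compact subset of $(0,\infty)$.

Under (C), $\operatorname{var}(U|z,Y)\le1/(1+\gamma)$. The derivative of $(a+\gamma)M$ is then at least $\kappa M/(1+\gamma)>0$, so the root is unique. □

In analyzing equivariant estimators we take $\Sigma=I$ and $\beta=(1,0,\ldots,0)'$, and write $n$ for $N$. Functions of $(U,Y,\ldots)$ are identified with the $n$-vectors of their values. We put $(f,g)_n=f'g/n$ and $\|f\|_n^2=(f,f)_n$, and write $f\approx g$ if $\|f-g\|_n\to0$ in probability. The next lemma is a version of the conditioning argument of Rangan, Schniter and Fletcher (2019) and Takeuchi (2020).

LEMMA 2. *Let $g_j(U,Y,Z_0,\ldots,Z_{j-1})$, $j=0,1,\ldots$, be square integrable. Here the $Z_j$ are jointly centered normal and independent of $(U,Y)$, with $\mathrm EZ_jZ_r=\mathrm Eg_jg_r$. Suppose each $g_j$ is orthogonal to $U,Z_0,\ldots,Z_{j-1}$. Then, on an enlarged probability space, there are $n$-vectors $Z^j$ such that the rows of $(U,Y,Z^0,Z^1,\ldots)$ are independent copies of $(U,Y,Z_0,Z_1,\ldots)$ and, for each $j$,*
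$$(P-\kappa I)g_j\approx\sqrt{\kappa a}\,Z^j .$$

PROOF. For $r\ge j$, the conditional mean of $Z_r$ given $(U,Y,Z_0,\ldots,Z_{j-1})$ is linear in $Z_0,\ldots,Z_{j-1}$. Hence $g_j$ is orthogonal to every $Z_r$. By linearity and the Gram–Schmidt procedure, we may assume that the $g_j$ are orthonormal.

Given $(U,Y)$, the range of $P$ is uniformly distributed among the $p$-dimensional subspaces containing $U$. Suppose $Z^0,\ldots,Z^{j-1}$ have been constructed. Let $L$ be the span of $U$ and of the vectors $g_r,Pg_r$ with $r<j$. This space is $P$-invariant. Given everything revealed so far, the law of $P$ is invariant under orthogonal maps fixing $L$ pointwise. Thus $P$ restricted to $L^\perp$ is a uniform projection of rank $p-O(1)$.

By the law of large numbers, the vectors $U$, $g_r$ and $(\kappa a)^{-1/2}(P-\kappa I)g_r$, $r<j$, are asymptotically orthonormal for $(\cdot,\cdot)_n$ and asymptotically orthogonal to $g_j$. Therefore $g_j\approx\sqrt n\,e$, where $e$ is the unit vector along the projection of $g_j$ on $L^\perp$. Now
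$$Pe=\lambda e+\{\lambda(1-\lambda)\}^{1/2}e^\circ,$$
where $\lambda=e'Pe\to\kappa$ and $e^\circ$ is uniform on the unit sphere orthogonal to $L$ and $e$. Multiply $e^\circ$ by an independent chi variable, and add an independent standard normal vector in the span of $L$ and $e$. This produces a standard normal $Z^j\approx\sqrt n\,e^\circ$ which is independent of the past. □

Call $f(U,Y,Z_0,\ldots,Z_{j-1})\in L^2$ *admissible* if it is orthogonal to $Z_0,\ldots,Z_{j-1}$. Put
$$\mu=\mathrm E[Uf],\qquad v=\mathrm Ef^2-\mu^2,\qquad\Gamma(f)=\frac{a\mu^2}{\kappa v}.$$
Apply Lemma 2 to $g_j=f-\mu U$ and use $PU=U$. This gives
$$(P-\kappa I)f\approx a\mu U+\sqrt{\kappa a}\,Z^j,\qquad\mathrm EZ_j^2=v,\qquad\|Pf-\mu U\|_n^2\to\kappa v.\tag{7.2}$$
If $\mu,v>0$, the right side of the first relation is a positive multiple of a score $z$ with $\gamma=\Gamma(f)$.

LEMMA 3. *Let $f$ be admissible with $\mu>0$. Let $\hat f\approx f$ be a function of $(Y,P)$, and let $b=(\mathbf X'\mathbf X)^{-1}\mathbf X'\hat f$. Then $\varrho(b)\to\{\Gamma(f)/(1+\Gamma(f))\}^{1/2}$ in probability.*

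PROOF. Write $\mathbf X=(U,\,Uc'+\tilde X)$, where the columns of $\tilde X$ are orthogonal to $U$. Given $(U,Y)$, the vector $c\sim N(0,I/|U|^2)$ is independent of $\tilde X$, and $P$ depends only on $U$ and the range of $\tilde X$.

Decompose $P\hat f=\tilde\mu U+h$ with $h$ in that range. By (7.2), $\tilde\mu\to\mu$ and $\|h\|_n^2\to\kappa v$. Writing $b=(b_1,b_2')'$, we have $\tilde Xb_2=h$ and $b_1=\tilde\mu-c'b_2$. In an orthonormal basis of its range, $\tilde X\tilde X'$ is a Wishart matrix of dimension $p-1$ with $n-1$ degrees of freedom, independent of the range. Hence $|b_2|^2$ is distributed as $|h|^2/\chi^2_{n-p+1}$, with independent numerator and denominator. It follows that $|b_2|^2\to\kappa v/a$ and $b_1\to\mu$. □

PROOF OF PROPOSITION 3. Fix $\gamma\in(0,\infty)$. Put $q=\gamma/(1+\gamma)$ and $\xi=\sqrt q\,U+\sqrt{1-q}\,Z$, which is a multiple of $z$. Let $\mathcal H_\gamma$ be the space of $f(z,Y)\in L^2$ orthogonal to $Z$, and let $\Pi$ be the projection on it. If $Z$ is a multiple of one of the $Z_r$, every element of $\mathcal H_\gamma$ is admissible.

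Consider $f_\gamma=m_\gamma-Mz$. Since $\sqrt\gamma\,\mathrm E[Zm_\gamma]=\gamma-\gamma(1-M)$, we have $f_\gamma\in\mathcal H_\gamma$. For $f\in\mathcal H_\gamma$ we have $\mathrm E[f_\gamma f]=(1-\gamma M)\mathrm E[Uf]$. Therefore
$$\Pi U=\frac{f_\gamma}{1-\gamma M},\qquad\Pi\xi=\sqrt q\,\Pi U .$$
Direct calculation gives, for $f_\gamma$,
$$\mu=1-(1+\gamma)M>0,\qquad v=M\mu,\qquad\Gamma(f_\gamma)=F(\gamma).\tag{7.3}$$

We argue by induction on $j$. For $j=0$, Lemma 3 and (7.2) apply to $f=\psi(Y)$. Suppose that $\xi^j\approx\xi$, where $\xi$ has parameter $\gamma=\gamma_{j,K}$. The functions $\phi_k$ and $\partial_x\phi_k$ are bounded and Lipschitz, so $d_k$ and the ridge coefficients converge in probability to their population values. Hence $f^{j+1}\approx f_K$, where $f_K$ is the population ridge fit of $\xi$ on the functions $\phi_k-\xi\,\mathrm E\partial_x\phi_k$, $k\le K$.

By Stein's identity, $\mathrm E\partial_x\phi=\mathrm E[Z\phi]/\sqrt{1-q}$. These functions therefore belong to $\mathcal H_\gamma$, and their span over all $k$ is dense in it. Now let $K\to\infty$, so that $\gamma_{j,K}\to\gamma_j$. Comparison with fixed finite combinations shows that the minimized ridge criterion has upper limit at most $\mathrm E(\xi-\Pi\xi)^2$ evaluated at $\gamma_j$. This last quantity is continuous in $\gamma$, because $M$ is. By Pythagoras' theorem, $\mathrm E(f_K-\Pi\xi)^2\to0$.

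Thus, for large $K$, $f_K$ has $\mu,v>0$, and $\gamma_{j+1,K}=\Gamma(f_K)\to F(\gamma_j)$. Lemma 3 and (7.2) complete the induction.

Finally, $(\mathrm EU\psi)^2\le\{1-M(0)\}\mathrm E\psi^2$, so $\gamma_0\le F(0)$. Since $F$ is continuous and nondecreasing, $\gamma_j$ increases to its least fixed point, or to $\infty$ if there is none. □

PROOF OF THEOREM 1. If $b'\Sigma b=1$, then $X'b-\varrho(b)U$ is centered and independent of $(U,Y)$. Hence
$$\mathrm E[\psi(Y)X'b]=\varrho(b)\,\mathrm E[U\psi(Y)].$$
There are $O(\log^2n)$ candidates, and they are independent of the validation sample. By Chebyshev's inequality, (3.1) equals $\varrho(b)\mathrm E[U\psi]+o_P(1)$ uniformly over them. Thus $\varrho(\hat b_n)\ge\varrho(b^{j,K})-o_P(1)$ for each fixed $(j,K)$. Now apply Proposition 3, letting $K\to\infty$ and then $j\to\infty$. Uniformity over $\Theta_n$ follows from equivariance. □

PROOF OF THEOREM 2. In this proof $\kappa$ and $a$ stand for $p/n$ and $1-p/n$, except in limiting expressions.

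*Step 1: A least favorable prior.* Let $b\in\mathbb R^p$ have density proportional to $(1+\kappa|b|^2)^{-n/2}$. Then $\kappa|b|^2$ is a ratio $\chi^2_p/\chi^2_{n-p}$ of independent variables. Hence $|b|^2=1/a+O_P(n^{-1/2})$, and each moment of $|b|$ is bounded for large $n$.

Given $b$, let $X_i\sim N\{0,(I+\kappa bb')^{-1}\}$ and $Y_i\sim Q(\cdot|X_i'b)$. The variance of $X_i'b$ is
$$\sigma_b^2=\frac{|b|^2}{1+\kappa|b|^2}=1+O_P(n^{-1/2}),$$
and $\sigma_b^2\le1/\kappa$. The normalization is corrected in Step 4. We also reveal $\zeta=\tau b+\sqrt\tau g$, as in Lemma 1.

Put $l(y,u)=\ell(y,u)-\kappa u^2/2$. Take as reference measure Lebesgue measure for $b$, standard normal $X_i$, $Y_i\sim\nu$ and $\zeta\sim N(0,\tau I)$. The determinants cancel the prior, and the joint density is proportional to
$$\exp\Big\{\zeta'b-\tau|b|^2/2+\sum_il(Y_i,X_i'b)\Big\}.\tag{7.4}$$
Write $\langle\cdot\rangle$, $\bar b$ and $\mathrm{Cov}$ for the posterior expectation, mean and covariance. A superscript $\circ$ indicates that the first observation is omitted. By Lemma 1, we can choose $\tau\in[1,\sqrt n\,]$ so that
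$$\mathrm E\operatorname{tr}(\mathrm{Cov}^2)+\mathrm E\operatorname{tr}\{(\mathrm{Cov}^\circ)^2\}=O(n^{-1/2}).\tag{7.5}$$

The true $b$ is a draw from the posterior. Thus (7.5) implies $\bar b'(b-\bar b)\to0$ in probability, and hence in every $L^r$. The same holds with $\bar b^\circ$. Define
$$w=a|\bar b|^2,\qquad e_i=\dot l(Y_i,X_i'b),\qquad G=\langle e\rangle .$$
By (B), $e_i$ and $G_i$ have bounded fourth moments. Pass to a subsequence along which $w^\circ=a|\bar b^\circ|^2$ converges in law to some $w_\infty$. Since $|b-\bar b^\circ|^2=(1-w^\circ)/a+o_P(1)$, we have $0\le w_\infty\le1$.

*Step 2: The effect of one observation.* Let $\mathrm P^\circ$ be the law under which $(X_1,Y_1)\sim N(0,I)\times\nu$ is independent of everything else. The actual law has density
$$L=(1+\kappa|b|^2)^{1/2}\exp l(Y_1,X_1'b)$$
with respect to $\mathrm P^\circ$, and $\langle\,\cdot\,\rangle=\langle\,\cdot\,L\rangle^\circ/\langle L\rangle^\circ$.

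Let $b^1,b^2$ be independent draws from $\langle\cdot\rangle^\circ$. By (7.5), $(b^1-\bar b^\circ)'(b^2-\bar b^\circ)\to0$. Under $\mathrm P^\circ$, therefore,
$$\big(w^\circ,\ X_1'\bar b^\circ,\ X_1'(b^1-\bar b^\circ),\ X_1'(b^2-\bar b^\circ)\big)\rightsquigarrow(w_\infty,\omega,N_1,N_2).$$
Given $w_\infty$, the last three variables are independent centered normals with variances $w_\infty/a$, $(1-w_\infty)/a$ and $(1-w_\infty)/a$.

Let $k$ be bounded and continuous. Expanding the square shows that $\langle k(X_1'b)\rangle^\circ$ differs by $o(1)$ in $L^2(\mathrm P^\circ)$ from the integral of $k$ against the normal law with mean $X_1'\bar b^\circ$ and variance $(1-w^\circ)_+/a$.

Put $U=\omega+N_1$. Then $L$ converges in law to $L_\infty=a^{-1/2}\exp l(Y_1,U)$, which has mean 1 because $U\sim N(0,1/a)$. Hence $L$ is uniformly integrable under $\mathrm P^\circ$. So is $e_1L$, since $\mathrm E^\circ[e_1^2L]$ is bounded. Apply the preceding paragraph, for each fixed value of $Y_1$, to truncations of $e^l$ and $\dot le^l$, and remove the truncation by uniform integrability. Jointly with $(w^\circ,L)$, we obtain
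$$G_1\rightsquigarrow\frac{\mathrm E^\circ[\dot l(Y_1,U)L_\infty|\omega,Y_1,w_\infty]}{\mathrm E^\circ[L_\infty|\omega,Y_1,w_\infty]}.$$

By Le Cam's third lemma, the same convergence holds under the actual law, with the limit law tilted by $L_\infty$. Given $w_\infty$, the tilted law has $U\sim N(0,1)$ and $Y_1\sim Q(\cdot|U)$. Independently of $Y_1$ given $U$, it has $\omega\sim N\{w_\infty U,\,w_\infty(1-w_\infty)/a\}$. This is the experiment of Section 2.4 with
$$\gamma=\gamma(w_\infty),\qquad\gamma(w)=aw/(1-w).$$
The limit of $G_1$ is $\mathrm E[\dot l|\omega,Y_1,w_\infty]$. Its conditional second moment is $J\{\gamma(w_\infty)\}$, where $J(\infty)=\mathrm E\dot l^2<\infty$.

We also have $w-w^\circ\to0$. Indeed, $\bar b-\bar b^\circ=\langle(b-\bar b^\circ)L\rangle^\circ/\langle L\rangle^\circ$, and the denominator has a positive limit. For any $B$, the part $L\wedge B$ contributes at most $B\|\mathrm{Cov}^\circ\|^{1/2}\to0$ to the norm of the numerator. The contribution of $(L-B)_+$ has $\mathrm P^\circ$-mean at most $\{\mathrm E|b-\bar b^\circ|^2\,\mathrm P[L>B]\}^{1/2}$, which is uniformly small for large $B$.

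By exchangeability and the fourth moment bound, every compactly supported continuous $\varphi$ satisfies
$$\mathrm E[\varphi(w)|G|^2/n]\to\mathrm E[\varphi(w_\infty)J\{\gamma(w_\infty)\}].\tag{7.6}$$

*Step 3: An equation for $w_\infty$.* Let $\varphi$ be smooth with compact support. Integrating the $b$-gradient of (7.4) gives $\mathbf X'G=\tau\bar b-\zeta$. Since $\mathrm E|\zeta|^2=O(n^{3/2})$,
$$\mathrm E[\varphi(w)\,e'\mathbf X\bar b]=\mathrm E[\varphi(w)\,G'\mathbf X\bar b]=o(n).\tag{7.7}$$

We evaluate the left side by Gaussian integration by parts in each entry $X_{ir}$, holding $(b,Y,\zeta)$ fixed in (7.4). The derivative of $\bar b$ is $\langle e_ib_r(b-\bar b)\rangle$. All terms below are integrable by the moment bounds, so Fubini's theorem justifies both the differentiation and the integration by parts. After conditioning on the data in the last two terms, the left side of (7.7) equals
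$$
\begin{aligned}
&\mathrm E\Big[\varphi(w)\,\bar b'b\sum_i\{\ddot l(Y_i,X_i'b)+e_i^2\}\Big]+\mathrm E[\varphi(w)\,(G'e)\,b'(b-\bar b)]\\
&\qquad+2a\,\mathrm E[\varphi'(w)\,(G'e)\,(\bar b'b)\,\bar b'(b-\bar b)].
\end{aligned}
$$

Given $b$, the summands in the first term are independent, with mean $-\kappa+\kappa^2\sigma_b^2$ and bounded variance. Their average therefore tends to $-\kappa a$ in $L^2$. Also $G'e/n$ is bounded in $L^2$, and $\langle G'e\rangle=|G|^2$. Finally, in $L^2$,
$$\bar b'b=w/a+o(1),\qquad b'(b-\bar b)=(1-w)/a+o(1),\qquad(\bar b'b)\,\bar b'(b-\bar b)=o(1).$$
Dividing by $n$ and using (7.6) and (7.7), we obtain
$$\mathrm E\big[\varphi(w_\infty)\{(1-w_\infty)J(\gamma(w_\infty))-\kappa aw_\infty\}\big]=0 .$$
Since $\varphi$ is arbitrary, the expression in braces vanishes almost surely. This excludes $w_\infty=1$ and, by (7.1), makes $\gamma(w_\infty)$ a root of (2.2). The subsequence was arbitrary, so $w\le w_++o_P(1)$, where $\gamma(w_+)=\gamma_+$.

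*Step 4: Conclusion.* Let $\tilde b_n$ be any estimator, scaled to unit Euclidean length when nonzero. By (7.5), $\tilde b_n'b=\tilde b_n'\bar b+o_P(1)$. Its squared Euclidean cosine with $b$ therefore satisfies
$$c_n\le w+o_P(1)\le w_++o_P(1).$$

Now change the variance of $X_i$ in the direction of $b$ so that $X_i'b$ has variance exactly 1, and keep everything else. The new covariance $\Sigma_b$ has eigenvalue $|b|^{-2}\to a$ along $b$ and 1 elsewhere, and $(b,\Sigma_b)\in\Theta_n$. Given $b$, only the variance of the $n$ normal variables $X_i'b$ has changed, by $O_P(n^{-1/2})$. The new joint law is thus contiguous to the old one, and the bound on $c_n$ persists. Under the new law,
$$\frac{\varrho(\tilde b_n)^2}{1-\varrho(\tilde b_n)^2}=\frac{c_n}{|b|^2(1-c_n)}\le\gamma_++o_P(1).$$
The maximum risk is at least the Bayes risk, which proves the first assertion. For an equivariant estimator the law of $\varrho$ does not depend on the parameter, which proves the second. □

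PROOF OF THEOREM 3. The lower bound follows from Theorem 2 and the inequality $|x-\theta|_\Sigma^2\ge s^2\{1-\varrho(x)^2\}$.

By (7.2), $\hat\mu\to\mathrm E[U\psi]$. With $S(t)=\mathrm P[T>t]$, independence of the censoring gives $\mathrm E[U\psi]=\mathrm P[V>t_1]\,D\{s,S(t_1)\}$.

The function $D$ is continuous. It is also strictly increasing in $s$ when $0<S<1$. To see this, take $s_1<s_2$. The functions $u\mapsto\exp\{-H(s_r,S)e^{s_ru}\}$, $r=1,2$, have equal means and cross exactly once, at $u_0$ say. The second minus the first has the sign of $u_0-u$, so its covariance with $U$ is negative.

Since $\hat S$ is consistent, $\hat s\to s$. Since $\Lambda_0(t)=H\{s,S(t)\}$, the claim about $\hat\Lambda_0$ follows.

Scale $\hat b_n$ so that $|\hat b_n|_\Sigma=1$. As in the proof of Theorem 1, the factor multiplying $\hat b_n$ in $\hat\theta_n$ is $s\varrho(\hat b_n)+o_P(1)$. Hence
$$|\hat\theta_n-\theta|^2_\Sigma=s^2\{1-\varrho(\hat b_n)^2\}+o_P(1).$$
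By Theorems 1 and 2, $1-\varrho(\hat b_n)^2\to1/(1+\gamma_*)$ in probability. □

PROOF OF THEOREM 4. The estimator $\tilde\theta_n$ is equivariant. If the theorem fails, Theorem 2 implies that along a subsequence $\varrho(\tilde\theta_n)^2\to q_*=\gamma_*/(1+\gamma_*)$ in probability. We work along this subsequence and write $m=m_{\gamma_*}$.

*Step 1: An efficient comparison estimator.* Run the recursion on the full sample with $Q$ known. That is, take $f_0=\psi$ and $f_{j+1}=f_{\gamma_j}(z_j,Y)$, where $z_j$ is the multiple of $(P-\kappa I)f_j$ described after (7.2). These functions are Lipschitz in $z$, since $0\le\partial_zm_\gamma=\operatorname{var}(U|z,Y)\le1$. Thus Lemma 3 applies. By (7.2) and (7.3), for $j\ge1$,
$$\Gamma(f_j)=\gamma_j,\qquad Pf_j\approx\kappa\{f_j+M(\gamma_{j-1})z_j\}.$$

The average of $f_j$ and $f_{j+1}$ is admissible and defines an equivariant estimator. By Theorem 2, its value of $\Gamma$ is at most $\gamma_*$. Since $\gamma_j\to\gamma_*$ and $\mathrm E[Uf_j]$ has a positive limit, the parallelogram identity gives $\mathrm E(f_{j+1}-f_j)^2\to0$.

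Let $z=\gamma_*U+\sqrt{\gamma_*}Z$, with the same standard normal $Z$ as in $z_j$. Then $f_j-\{m(z,Y)-M(\gamma_*)z\}\to0$ in $L^2$ as $j\to\infty$.

Let $\mathcal N$ be the orthogonal complement of $m$ and $z$ in $L^2(z,Y)$. Each $k\in\mathcal N$ is orthogonal to $U$ and $Z$, and hence is admissible. The normal variable which Lemma 2 attaches to $k$ has covariance $\mathrm E[kf_j]$ with $Z_j$, and this tends to 0 as $j\to\infty$.

Now let $j$ grow sufficiently slowly with $n$. We obtain an equivariant estimator $b$ with $\varrho(b)\to\sqrt{q_*}$ such that
$$\mathbf Xb\approx m,\qquad Pk\approx\kappa k+Z^k\tag{7.8}$$
for every $k$ in a countable dense subset of $\mathcal N$. The rows of $(U,Y,z,Z^k)$ are independent and identically distributed, and $Z^k$ is centered normal and independent of $(U,Y,z)$.

*Step 2: The partial likelihood fit is proportional to $m$.* Both vectors $\tilde\theta_n/|\mathbf X\tilde\theta_n|\pm b/|\mathbf Xb|$ are equivariant, so their squared correlations are at most $q_*+o_P(1)$. The singular values of $\mathbf X/\sqrt n$ are bounded away from 0 and $\infty$ with probability tending to 1. For one choice of sign, we therefore have a combination, with comparable positive weights, of two unit vectors whose correlations both tend to $\sqrt{q_*}$ or both to $-\sqrt{q_*}$. Its squared correlation would exceed $q_*$ unless the two unit vectors merged. Hence $\tilde u=\mathbf X\tilde\theta_n$ satisfies $\tilde u/c_n\approx m$ for some random scalars $c_n$.

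The $c_n$ are bounded with probability tending to 1. To see this, let $n_i$ be the size of the risk set at $V_i$. The partial likelihood at $\tilde\theta_n$ is at least that at 0, so
$$\sum_i\delta_i\Big\{\log\Big(n_i^{-1}\sum_{r:V_r\ge V_i}e^{\tilde u_r}\Big)-\tilde u_i\Big\}\le0 .$$
By Jensen's inequality, each logarithm is at least $-|\tilde u|/\sqrt{n_i}$. Also $\sum_in_i^{-1/2}\le2\sqrt n$. Thus the terms $-\tilde u_i$ and the logarithms for failures after $t_1$ contribute at least $-A|c_n|n$, for a constant $A$.

Given $Y$, the variable $m$ is unbounded in both directions. For each $B$, a fraction at least $\pi_B>0$ of the sample therefore has $V_r>t_1$ and $\tilde u_r\ge B|c_n|$. Every failure up to $t_1$ then has logarithm at least $B|c_n|+\log\pi_B$. Such failures form a positive fraction of the sample, so a large fixed $B$ bounds $|c_n|$.

*Step 3: The residuals.* Let $\tilde\Lambda$ be the Breslow estimator and put $\tilde r_i=\delta_i-\tilde\Lambda(V_i)e^{\tilde u_i}$. The score equation is $P\tilde r=0$. As in KLF, the self-consistency equation for the hazard gives a bound which does not depend on the true law. Here it yields
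$$\sum_i\tilde\Lambda(V_i)e^{\tilde u_i}=\sum_i\delta_i,\qquad\sum_{V_i\le t}\tilde r_i=\tilde\Lambda(t)\sum_{V_i>t}e^{\tilde u_i}.\tag{7.9}$$
In particular, $\sum|\tilde r_i|\le2n$.

We use the theorem of Kashin (1977) and Szarek (1978): with probability tending to 1, all $x$ in a uniformly distributed subspace of $\mathbb R^n$ of codimension $p\sim\kappa n$ satisfy $|x|\le A_\kappa n^{-1/2}\sum|x_i|$. Applied to the kernel of $\mathbf X'$, it shows that $\|\tilde r\|_n$ is bounded.

Pass to a subsequence along which the preceding limits and bounds hold almost surely. Include among them the uniform laws of large numbers for truncations of the functions $\delta-\Lambda(V)e^{cm}$, and for their products with $k$ and $Z^k$, where $\Lambda$ is monotone and $c$ is bounded. These laws hold because the monotone functions form a Glivenko–Cantelli class.

Fix a sample point. By Helly's theorem, along a further subsequence $c_n\to c$ and $\tilde\Lambda\to\Lambda$ pointwise. The first identity in (7.9) gives $\Lambda(V)<\infty$ almost surely. Then $\tilde r-h\to0$ in empirical measure, where
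$$h=\delta-\Lambda(V)e^{cm(z,Y)},$$
and $h\in L^2$ by Fatou's lemma. Since $\|\tilde r\|_n$ is bounded, (7.8) gives
$$0=(\tilde r,Pk)_n=\kappa(\tilde r,k)_n+(\tilde r,Z^k)_n+o(1)\to\kappa\,\mathrm E[hk].$$
Thus $h$ is orthogonal to $\mathcal N$, and there are constants $\alpha_1,\alpha_2$ with
$$\delta-\Lambda(V)e^{cm}=\alpha_1m+\alpha_2z\quad\text{almost surely}.\tag{7.10}$$

Moreover, $h$ is not almost surely 0. Otherwise the second identity in (7.9) would force $\Lambda(t)=0$ whenever $\mathrm P[V>t]>0$, and then $h=1$ on failures.

*Step 4: A contradiction.* Choose an outcome $y=(t,1)$ with $\Lambda_0(t)>0$ at which (7.10) holds for all $z$. Put $\rho=1+\gamma_*$ and
$$\Psi(z)=\log\int\exp\{-\rho u^2/2+(z+s)u-\Lambda_0(t)e^{su}\}\,du .$$
Then $m(z,y)=\Psi'(z)$, and $\Psi''<1/\rho$ everywhere by the Brascamp–Lieb inequality. As $z\to-\infty$,
$$\Psi(z)=\frac{(z+s)^2}{2\rho}+\text{const}+o(1),\qquad\Psi'(z)=\frac{z+s}{\rho}+o(1).\tag{7.11}$$
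In particular, $\Psi'$ is not affine.

If $c\Lambda(t)=0$, the left side of (7.10) is constant in $z$. Then $\alpha_1=\alpha_2=0$, which was excluded in Step 3. If $c<0$ and $\Lambda(t)>0$, the left side grows exponentially as $z\to-\infty$, while the right side grows at most linearly. Thus $c>0$ and $\Lambda(t)>0$.

Letting $z\to-\infty$ in (7.10) now gives $\alpha_1=\rho/s$ and $\alpha_2=-1/s$. By (3.2), equation (7.10) becomes
$$\Lambda(t)e^{c\Psi'(z)}=\Lambda_0(t)e^{\Psi(z+s)-\Psi(z)}\qquad\text{for all }z .$$
Taking logarithms and using (7.11), we find that $c=s$ and that
$$\Psi(z+s)-\Psi(z)-s\Psi'(z)=\frac{s^2}{2\rho}\qquad\text{for all }z .$$
By Taylor's theorem, this contradicts $\Psi''<1/\rho$. □
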